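\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\de}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\UU}{\mathbb U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sJ}{\mathsf J}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Black Holes with Dirac Hair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct stationary, axisymmetric, asymptotically flat black hole solutions of the four-dimensional Einstein-Dirac-Maxwell equations whose Dirac field is non-zero, time-periodic and normalizable. They exist for every mass $\mu>0$ and every charge $e$ of the field, and they bifurcate from extreme Kerr-Newman black holes of any prescribed mass. For any given $k$ they can be chosen of class $C^k$ up to and including the event horizon, which is degenerate. The proof represents the extreme Kerr-Newman solution as a smooth instanton on $\RR^4$, in which the horizon is an ordinary point.
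\end{abstract}

\maketitle

\section{Introduction}

A basic question in black hole physics is which matter fields can remain in equilibrium outside an event horizon. A massive scalar field can. It has bound states on the Kerr background at the threshold of superradiance \cite{Hod}, and these give rise to black holes with scalar hair, found numerically in \cite{HR} and constructed rigorously by Chodosh and Shlapentokh-Rothman \cite{CSR}. The Dirac field is not superradiant, and most of what is known about it points the other way.

For the linear equation, normalizable time-periodic solutions were excluded on the Reissner-Nordstr\"om background in \cite{FSY1} and on the non-extreme Kerr-Newman background in \cite{FKSY}. Belgiorno and Cacciatori proved the same for non-extreme Kerr-Newman-AdS black holes \cite{BC}, leaving the extreme case open, and then treated the de Sitter case \cite{BC2}; see also \cite{WZ,FWZ}. The exception is due to Schmid \cite{Schmid}, who characterized the bound states on the extreme Kerr-Newman background and showed that they occur on extreme Kerr for a discrete set of parameters (cf.\ \cite{WY}).

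The question behind these works is whether a black hole can carry a Dirac field when back-reaction is included. For static, spherically symmetric solutions of the Einstein-Dirac-Maxwell system, Finster, Smoller and Yau \cite{FSY2} answered no: by a proof for non-extreme horizons, and numerically for extreme ones. A similar result holds with Yang-Mills fields \cite{FSY3}. To our knowledge no black hole with regular Dirac hair has been found, rigorously or numerically; see the discussion in \cite{Cond}.

We show that such black holes exist (Theorem \ref{main}). They bifurcate from bound states of the kind described by Schmid. The general scheme follows \cite{CSR}: one passes to twist potentials corrected for the presence of matter, and uses the mass of the field as a bifurcation parameter. The horizon, however, has to be degenerate, and this raises two new difficulties.

The first is that the horizon becomes a singular point of the reduced equations, a puncture of a harmonic map \cite{Weinstein,HKWX}. We remove it by lifting the problem to $\CC^2$, where the extreme Kerr-Newman solution becomes a smooth Hermitian-Einstein metric. The linearized equations are then a covariant Laplace equation on $\RR^4$, and regularity at the horizon is interior elliptic regularity. The link between the Ernst equation and self-dual gauge fields goes back to \cite{Witten,Ward}, and the use of the Hopf map to remove a point singularity to \cite{Kron}.

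The second difficulty is that matter tends to make degenerate horizons singular \cite{HKS}. The nonlinearity couples all angular modes of the spinor with a given azimuthal number $m$, so all of them must decay fast at the horizon. We achieve this by taking $m$ large and the black hole strongly charged.

The paper is organized as follows. Section \ref{field} contains the field equations and the main theorem. In section \ref{dirac} we reduce the Dirac equation, and in section \ref{eigen} we find a simple bound state and prove a Fredholm property. Section \ref{grav} solves the Einstein-Maxwell equations with prescribed sources. The coupled system is solved in section \ref{coupled}, and section \ref{reg} establishes regularity on the axis and at the horizon. An appendix collects two facts about even functions.

\section{The field equations.}\label{field}

We use units $G=c=\hbar=1$ and signature $(-+++)$. Let $\alpha^1,\alpha^2,\alpha^3,\beta$ be anticommuting Hermitian matrices with square one, and let $\alpha^0=1$. In an orthonormal frame, with $D=\nabla-\ii eA$ and $F=dA$, the Einstein-Dirac-Maxwell equations are
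\begin{equation}\label{EDM}
\begin{gathered}
\ii\alpha^jD_j\psi=\mu\beta\psi,\qquad \nabla_iF^{ij}=-4\pi e\,\psi^\dagger\alpha^j\psi,\\
G_{ij}=2F_{il}F_j{}^l-\tfrac12g_{ij}F^2+8\pi T_{ij},\qquad T^{ij}=-\operatorname{Re}\big(\ii\psi^\dagger\alpha^{(i}D^{j)}\psi\big).
\end{gathered}
\end{equation}
Taking the trace shows that the scalar curvature is $8\pi\mu\,\psi^\dagger\beta\psi$. If $(g,A,\psi)$ is a solution with parameters $(c\mu,ce)$, $c>0$, then
\begin{equation}\label{scale}
(c^2g,\ cA,\ c^{-1/2}\psi)
\end{equation}
is a solution with parameters $(\mu,e)$. Our result is the following.

\begin{theorem}\label{main}
Let $\mu>0$, $e\in\RR$, $M>0$ and an integer $k\ge3$ be given. For every sufficiently large $m\in\mathbb N+\frac12$ there are an extreme Kerr-Newman solution $(g_0,A_0)$, of mass $M$ and rotation parameter $a\sim M^2(\mu+|e|)/m$, and a family $(g_\varepsilon,A_\varepsilon,\psi_\varepsilon)$, $0<\varepsilon<\varepsilon_0$, of solutions of \eqref{EDM} with these properties.
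\begin{enumerate}
\item[(i)] The fields are of class $C^k$ on $\RR\times[0,\infty)_r\times S^2$, boundary included. The boundary $\{r=0\}$ is a degenerate Killing horizon and is the future event horizon of the exterior $\{r>0\}$.
\item[(ii)] The metric and the Maxwell field are stationary, axisymmetric and asymptotically flat. In suitable Cartesian coordinates and gauge, the deviation of $g_\varepsilon$ from the Minkowski metric and the potential $A_\varepsilon$ are $O(r^{-3/4})$, and each of the first $k$ derivatives gains a power of $r^{-1}$.
\item[(iii)] The spinor depends on the time and azimuth of these coordinates through $\ee^{-\ii\omega_\varepsilon t+\ii m\hat\phi}$, with $0<\omega_\varepsilon<\mu$. It decays exponentially, and $0<\int_{t=0}\psi_\varepsilon^\dagger\psi_\varepsilon<\infty$. The scalar curvature does not vanish identically, so $g_\varepsilon$ is not a Kerr-Newman metric.
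\item[(iv)] As $\varepsilon\to0$ the fields tend to $(g_0,A_0,0)$ in $C^k$ on compact subsets of the exterior.
\end{enumerate}
\end{theorem}

By \eqref{scale} we may assume $M=1$.

\subsection{Stationary and axisymmetric fields}

On the half-plane $\HH=\{(\rho,z):\rho>0\}$ put $\rho=r\sin\theta$, $z=r\cos\theta$ and $s=\log r$. Its boundary consists of two half-axes and the point $r=0$, which will be the horizon. The symbols $\Delta$, $\dv$, $\star$ and $\cdot$ refer to $d\rho^2+dz^2$. We look for fields
\begin{equation}\label{ansatz}
\begin{gathered}
g=\ee^{2U}(d\phi-\Omega\,dt)^2+\ee^{-2U}\big[-W^2dt^2+\ee^{2\gamma}(d\rho^2+dz^2)\big],\\
A=\chi\,(d\phi-\Omega\,dt)+\Phi\,dt,
\end{gathered}
\end{equation}
where the six coefficients are functions on $\HH$. Define the one-forms
\begin{gather*}
p=\ee^{2U}W^{-1}\star(d\Phi-\chi\,d\Omega),\qquad q=\tfrac12\ee^{4U}W^{-1}\star d\Omega,\\
\vartheta=(\vartheta^0,\vartheta^1,\vartheta^2,\vartheta^3)=(dU,\ \ee^{-2U}q,\ \ee^{-U}d\chi,\ \ee^{-U}p).
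\end{gather*}
Then
\begin{equation}\label{inv}
d\Omega=-2W\ee^{-2U}\star\vartheta^1,\qquad d\Phi=\chi\,d\Omega-W\ee^{-U}\star\vartheta^3 .
\end{equation}
With $\dv_W=W^{-1}\dv W$, put
\begin{align*}
\cT_0(\vartheta)&=\dv_W\vartheta^0+2|\vartheta^1|^2+|\vartheta^2|^2+|\vartheta^3|^2,&
\cT_1(\vartheta)&=\dv_W\vartheta^1-2\vartheta^0\!\cdot\vartheta^1,\\
\cT_2(\vartheta)&=\dv_W\vartheta^2-\vartheta^0\!\cdot\vartheta^2-2\vartheta^1\!\cdot\vartheta^3,&
\cT_3(\vartheta)&=\dv_W\vartheta^3-\vartheta^0\!\cdot\vartheta^3+2\vartheta^1\!\cdot\vartheta^2 .
\end{align*}
The equations $\cT_1=\cT_3=0$ say that the right-hand sides of \eqref{inv} are closed.

Up to a divergence, the density $\sqrt{-g}\,(R-F^2)$ equals
\[
2\nabla W\cdot\nabla\gamma-2W\big(|\vartheta^0|^2-|\vartheta^1|^2+|\vartheta^2|^2-|\vartheta^3|^2\big).
\]
Varying $\gamma,\Phi,\Omega,U,\chi,W$ in turn gives
\begin{equation}\label{six}
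\begin{gathered}
\Delta W=S_1,\qquad dp=S_2\,r\,dr\wedge d\theta,\qquad d(q-2\chi p)=S_3\,r\,dr\wedge d\theta,\\
\cT(\vartheta)=(S_4,0,S_5,0),\qquad \Delta\gamma+\textstyle\sum_{j=0}^3|\vartheta^j|^2=S_6 .
\end{gathered}
\end{equation}
The sources $S_j$ come from the variation of the Dirac action. They are linear combinations of the frame components of $T$ and of $e\psi^\dagger\alpha^j\psi$, with coefficients polynomial in $W^{\pm1},\ee^{\pm U},\ee^{\gamma},\chi$. We need nothing else about them.

Suppose that $T$ has no mixed components between the $(t,\phi)$ and $(\rho,z)$ directions, and that the current has no $\rho,z$ components. Then \eqref{six} is equivalent to the Maxwell equations together with all the Einstein equations except their trace-free $(\rho,z)$ part. In the complex coordinate $\xi=z+\ii\rho$, this remaining part is $\mathcal Q=0$, where
\begin{equation}\label{constraint}
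\mathcal Q=2\gamma_\xi W_\xi-W_{\xi\xi}-2W\textstyle\sum_{j=0}^3(\vartheta^j_\xi)^2-8\pi WT_{\xi\xi}
\end{equation}
is $W$ times the $\xi\xi$ component of the difference between the two sides of the Einstein equations. We shall also use
\[
\ell=\log(W/\rho),\qquad \sigma=U-\log\rho,\qquad \zeta=\gamma-2U+\log\rho .
\]
Absence of conical singularities means that $\zeta=0$ on the axis.

\subsection{The extreme Kerr-Newman solution}

Let $a^2+Q^2=1$. The Boyer-Lindquist radius is $\hat r=r+1$. Put $\Sigma=\hat r^2+a^2\cos^2\theta$ and $\Pi=(\hat r^2+a^2)^2-a^2\rho^2$. In coordinates rotating with the horizon, the solution is \eqref{ansatz} with
\begin{equation}\label{KN}
\begin{gathered}
W=\rho,\qquad \ee^{2U}=\frac{\Pi\sin^2\theta}{\Sigma},\qquad \ee^{2\gamma}=\frac{\Pi\sin^2\theta}{r^2},\qquad \chi=\frac{aQ\hat r\sin^2\theta}{\Sigma},\\
\Omega=\frac{a(\hat r^2+a^2-r^2)}{\Pi}-\frac a{1+a^2},\qquad
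\Phi=\frac Q{1+a^2}-\frac{Q\hat r(\hat r^2+a^2)}{\Pi}.
\end{gathered}
\end{equation}
Both $\Omega$ and $\Phi$ vanish at $r=0$.

\subsection{Norms and constants}

Fix $\delta=\frac34$. Given $k$, we choose a large integer $n$, then a large integer $K$ depending on $n$, and finally a large $m$ depending on $K,\mu,e$. We put $\varrho=\rho/(1+r)$ and use three kinds of H\"older norms.

We write $f=O_j(\mathfrak w)$ if, on the disc of radius $\rho/2$ about any point of $\HH$, rescaled to unit size, the $C^{j,1/2}$ norm of $f$ is at most a constant times the value of $\mathfrak w$ at the centre.

We write $f=\bar O_j(\mathfrak w)$, for $\mathfrak w=\mathfrak w(r)$, if the same holds on the closed half-annuli $\{R\le r\le2R,\ \rho\ge0\}$. One-forms are measured by their $d\rho,dz$ components.

On $\RR^d\times\RR^d$, $d=2,3$, let $x_1,x_2$ be the moduli of the two variables. We identify functions of $(x_1,x_2)$ with functions on $\HH$ through
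\begin{equation}\label{lift}
z+\ii\rho=(x_1+\ii x_2)^2,\qquad\text{so that}\quad r=x_1^2+x_2^2,\quad \rho=2x_1x_2 .
\end{equation}
The space $C^j_\nu$ consists of the $C^{j,1/2}$ functions on $\RR^{2d}$ whose rescaled norms on large dyadic annuli are $O(r^{-\nu})$. For functions of $(x_1,x_2)$ it does not depend on $d$ (Appendix \ref{even}).

Near the axis and the origin each derivative costs at most a factor $\varrho^{-1}$. Hence
\begin{equation}\label{flat}
f=O_j\big(\varrho^{j+1}(1+r)^{-\nu}\big)\quad\Longrightarrow\quad f=\bar O_j\big((1+r)^{-\nu}\big)\ \text{ and }\ f\in C^j_\nu .
\end{equation}
The sources will lie in the Banach space
\[
\mathcal S=\big\{S=(S_1,\dots,S_6):\ S_j=O_{n+1}\big(\varrho^K(1+r)^{-4}\big)\big\}.
\]

\section{The Dirac equation.}\label{dirac}

Let $\tau_j$ be the Pauli matrices, and take
\[
\alpha^1=\tau_2\otimes\tau_1,\qquad\alpha^2=\tau_2\otimes\tau_3,\qquad\alpha^3=\tau_1\otimes1,\qquad\beta=\tau_3\otimes1 .
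\]
Thus $\alpha^1,\alpha^2$ are imaginary and $\alpha^3,\beta$ are real. We use the coframe $W\ee^{-U}dt$, $\ee^{\gamma-U}d\rho$, $\ee^{\gamma-U}dz$, $\ee^U(d\phi-\Omega\,dt)$, and put
\begin{equation}\label{spinor}
\psi=(W\ee^{\gamma-U})^{-1/2}\,\ee^{\ii m\phi}\,u(\rho,z).
\end{equation}
The frame rotates with $\phi$, which is why $m$ is a half-integer. The Dirac equation becomes $\cD u=0$, where
\begin{multline}\label{D}
\cD=-\ii(\alpha^1\de_\rho+\alpha^2\de_z)+\frac{\ee^\gamma}W(m\Omega-e\Phi)+\ee^{\gamma-2U}(m-e\chi)\alpha^3\\
+\mu\ee^{\gamma-U}\beta+\ii c_0\frac{\ee^{2U}}W\alpha^3(\Omega_\rho\alpha^1+\Omega_z\alpha^2).
\end{multline}
The last term comes from the totally antisymmetric part of the spin connection. The value of the real numerical constant $c_0$ plays no role. Note that $\cD$ has real coefficients.

\begin{lemma}\label{real}
If $u$ is real, then $T^{ij}=0$ and $\psi^\dagger\alpha^j\psi=0$ for $i\in\{0,3\}$, $j\in\{1,2\}$.
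\end{lemma}
\begin{proof}
The connection forms with indices $12$ and $03$ are combinations of $d\rho,dz$, and they multiply the real matrices $\alpha^1\alpha^2$ and $\alpha^3$. The other connection forms are combinations of $dt,d\phi$, and they multiply imaginary matrices. Hence, once the phase $\ee^{\ii m\phi}$ is removed, $D_1,D_2$ act on $u$ with real coefficients and $D_0,D_3$ with imaginary ones. It follows that $\ii\psi^\dagger\alpha^iD^j\psi$ and $\ii\psi^\dagger\alpha^jD^i\psi$ are imaginary. Finally, $\alpha^j$ is antisymmetric.
\end{proof}

Let $\cD_0$ be the operator \eqref{D} on the background \eqref{KN}. In Boyer-Lindquist coordinates, and in the gauge in which $A\to0$ at infinity, the spinor \eqref{spinor} has frequency
\begin{equation}\label{omega}
\omega=\frac{ma+eQ}{1+a^2}.
\end{equation}
We recall the separation of variables of \cite{Chandra,Page}, written in real form as in \cite{BC,Schmid}. One rotates the frame by the angle $\theta$, boosts it to Carter's frame with velocity $a\rho/(\hat r^2+a^2)$, multiplies the spinor by a chiral phase of angle $\frac12\arg(\hat r+\ii a\cos\theta)$, and makes a constant unitary change of basis. The result is
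\begin{equation}\label{sep}
\cD_0=r^{-3/2}M_1\,\cL\,M_2\,r^{1/2}.
\end{equation}
The matrices $M_1,M_2$ do not depend on $\mu,e,m$. They and their inverses are bounded, together with all their derivatives in $s$ and $\theta$. With $\sJ=\ii\tau_2$ and $b=2\omega-eQ$,
\begin{align}
\cL&=\big[\sJ\de_s+\mu(r+1)\tau_3-(\omega r+b)\big]\otimes1+\tau_1\otimes\UU,\label{L}\\
\UU&=\sJ\de_\theta+\Big(\frac m{\sin\theta}-a\omega\sin\theta\Big)\tau_1+a\mu\cos\theta\,\tau_3 .\notag
\end{align}
The sign of the last term depends on conventions and is irrelevant here. On the equator the chiral phase is trivial, so there $u^\dagger\beta u=(M_2u)^\dagger(\tau_3\otimes1)M_2u$.

The operator $\UU$ is essentially selfadjoint on $C_0^\infty(0,\pi)^2\subset L^2(d\theta)^2$ and has discrete simple spectrum \cite{BC,Schmid}. For $a=0$ it is the Dirac operator of the round sphere in the $m$-th azimuthal mode, with eigenvalues $\pm(m+\frac12+j)$, $j=0,1,\dots$. The terms containing $a$ are a perturbation of norm at most $a(|\omega|+\mu)$. By the Frobenius method, the eigenfunctions are $O(\sin^m\theta)$.

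\section{The eigenvalue equation.}\label{eigen}

We embed the parameters in the family $(c\mu,ce)$, keeping $a,Q,m$ fixed, and denote by a dot the derivative in $c$ at $c=1$. Let $\mathcal H^0=L^2(ds\,d\theta)\otimes\CC^4$ and $\kappa=\sqrt{\mu^2-\omega^2}$. The state we use satisfies the first of the two alternatives in \cite[Theorem 1]{Schmid}.

\begin{lemma}\label{bound}
For all large $m$ there are $a\sim(\mu+|e|)/m$ and $Q$, with $a^2+Q^2=1$ and $0<\omega<\mu$, such that the solutions of $\cL v=0$ in $\mathcal H^0$ are the multiples of
\[
v_0=r^\nu\ee^{-\kappa r}\,y\otimes\Theta(\theta),\qquad y=\binom{\sqrt{\mu+\omega}}{\sqrt{\mu-\omega}} .
\]
Here $\Theta$ is an eigenfunction of $\UU$ and $\nu=m+\frac12+O(1/m)$. Moreover $\langle v_0,\dot\cL v_0\rangle\ne0$.
\end{lemma}
\begin{proof}
Choose the sign of $Q$ so that $eQ\le0$. For $\omega\in[\mu/2,\mu]$, equation \eqref{omega} reads $ma=(1+a^2)\omega+|e|\sqrt{1-a^2}$. For large $m$ it has a unique solution $a\in(0,\frac12)$, which is $O(1/m)$ and continuous in $\omega$. The eigenvalues of $\UU$ are then within $O(1/m)$ of those for $a=0$. Let $\lambda_*$ be the smallest positive one, and $\Theta$ its eigenfunction.

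The function $\lambda_*\kappa-\mu(\omega-eQ)$ is positive at $\omega=\mu/2$ and negative at $\omega=\mu$. We fix $\omega$ at one of its zeros:
\begin{equation}\label{quant}
\lambda_*=\mu(b-\omega)/\kappa .
\end{equation}
Then $0<\kappa=O(1/m)$. Put $\nu=(b\omega-\mu^2)/\kappa$. This number is positive because $b\omega-\mu^2\ge\omega^2-\kappa^2$. By \eqref{quant}, $\nu^2=\lambda_*^2+\mu^2-b^2$, which gives the asymptotics of $\nu$.

Let $v\in\mathcal H^0$ be a weak solution, and expand it in eigenfunctions of $\UU$. The coefficient $R\in L^2(dr/r)^2$ belonging to an eigenvalue $\lambda$ solves
\begin{equation}\label{radial}
R'=(B_1+B_0/r)R,\qquad B_0=\lambda\tau_3-\mu\tau_1-b\sJ,\quad B_1=-\mu\tau_1-\omega\sJ .
\end{equation}
One has $B_1^2=\kappa^2$, $B_0B_1+B_1B_0=-2\nu\kappa$ and $B_0^2=\nu_\lambda^2$, where $\nu_\lambda=(\lambda^2+\mu^2-b^2)^{1/2}>\nu-1$. The components $R_\pm$ of $R$ in the eigenspaces $B_0=\pm\nu_\lambda$ therefore solve the hydrogen equations
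\[
R_\pm''=\Big(\kappa^2-\frac{2\nu\kappa}r+\frac{\nu_\lambda(\nu_\lambda\mp1)}{r^2}\Big)R_\pm .
\]
A non-zero square integrable $R_+$ requires $\nu-\nu_\lambda\in\{0,1,\dots\}$, and a non-zero $R_-$ requires $\nu-\nu_\lambda\in\{1,2,\dots\}$.

So if $R\ne0$, then $R_-=0$, $\nu_\lambda=\nu$, and $R$ is $r^\nu\ee^{-\kappa r}$ times a constant vector. By \eqref{radial} this vector is an eigenvector of $B_1$ with eigenvalue $-\kappa$, so it is a multiple of $y$. The equation $B_0y=\nu y$ holds exactly when $\lambda=\mu(b-\omega)/\kappa$, that is, when $\lambda=\lambda_*$. This proves the first assertion.

In the normalized state $v_0$, the mean of $r$ is $\nu/\kappa$, and $\mu\tau_3$ acts with mean $\omega$ on the first factor. Since $\dot\omega=eQ/(1+a^2)\le0$, the mean of $\dot\cL$ is $(\nu/\kappa)(\omega-\dot\omega)+O(1)$. This is positive for large $m$.
\end{proof}

From now on $a$ and $Q$ are those of Lemma \ref{bound}. The metric
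\[
h=(1+\rho^{-1})^2(d\rho^2+dz^2)=(r+1/\sin\theta)^2(ds^2+d\theta^2)
\]
on $\HH$ is complete and has bounded geometry. The operator $\hat\cD=\frac{\rho}{1+\rho}\cD$ is uniformly elliptic with respect to it. Cover $\HH$ by $h$-balls $B_i$ of a fixed small radius, with centres $p_i$ and bounded overlap. Let $\cX^j$ be the space of $\RR^4$-valued functions with
\[
\|u\|_{\cX^j}^2=\sum_i\mathfrak w(p_i)^{-2}\|u\|^2_{C^{j,1/2}(B_i,h)}<\infty,\qquad \mathfrak w=r^{-1/2}\rho^K\ee^{-\kappa r/2}.
\]

\begin{lemma}\label{fred}
For large $m$, the operator $\hat\cD_0:\cX^{n+2}\to\cX^{n+1}$ has a one-dimensional kernel $\RR u_0$, and its range is closed and of codimension one. The range does not contain $\dot{\hat\cD}_0u_0$. On the equator $u_0^\dagger\beta u_0>0$.
\end{lemma}
\begin{proof}
Let $\mathcal H^1=H^1(\HH,h)\otimes\CC^4$. Its squared norm is equivalent to
\[
\|v\|_1^2=\int\big(|v_s|^2+|v_\theta|^2+(r^2+\sin^{-2}\theta)|v|^2\big)\,ds\,d\theta .
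\]
Put $\Lambda=\kappa r/2-K\log\rho$. Then $\Lambda_s^2+\Lambda_\theta^2\le2K^2\sin^{-2}\theta+\kappa^2r^2/2$. So the operators $\cL_t=\ee^{t\Lambda}\cL\ee^{-t\Lambda}$, $0\le t\le1$, form a norm-continuous family $\mathcal H^1\to\mathcal H^0$.

Let $\cL^+=\cL+2(\omega r+b)$. Since $\sJ,\tau_1,\tau_3$ anticommute, $\cL^+\cL=-\de_s^2-\de_\theta^2+V$ with a matrix function $V$ satisfying
\[
\operatorname{Re}V\ge\frac{m^2-m-C}{\sin^2\theta}+\kappa^2r^2-Cr .
\]
Here $C$ depends only on $\mu$ and $e$. Take $m^2-m-C\ge2K^2+1$. For $v\in C_0^\infty$, integration by parts gives
\begin{align*}
\operatorname{Re}\langle v,\ee^{t\Lambda}\cL^+\cL\ee^{-t\Lambda}v\rangle
&\ge\int\big(|v_s|^2+|v_\theta|^2+(\sin^{-2}\theta+\tfrac12\kappa^2r^2-Cr)|v|^2\big)\,ds\,d\theta\\
&\ge c_1\|v\|_1^2-c_2\|v\|^2_{L^2(\mathcal K)},
\end{align*}
for some $c_1,c_2>0$ and some compact $\mathcal K\subset\HH$. The left-hand side is at most a constant times $\|v\|_1\|\cL_tv\|$. Hence each $\cL_t$ has closed range and finite-dimensional kernel, and its index does not depend on $t$ \cite[Ch.~IV, \S5]{Kato}.

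By Lemma \ref{bound} the index at $t=0$ is zero. For $m>K+1$ we have $\ee^\Lambda v_0\in\mathcal H^1$, and $\ee^{-\Lambda}$ is bounded. So $\ker\cL_1$ is spanned by $\ee^\Lambda v_0$, and the range of $\cL_1$ is the orthogonal complement of $\ee^{-\Lambda}v_0$. Again by Lemma \ref{bound}, this range does not contain $\ee^\Lambda\dot\cL v_0$.

By \eqref{sep}, the same statements hold for $\hat\cD_0:\mathfrak wH^1(h)\to\mathfrak wL^2(h)$, with kernel spanned by $r^{-1/2}M_2^{-1}v_0$. Since $\hat\cD_0$ is real, they hold for real functions as well.

If $u\in\mathfrak wH^1(h)$ and $\hat\cD_0u\in\cX^{n+1}$, summing the interior Schauder estimates over the balls gives $u\in\cX^{n+2}$. So the kernel in $\cX^{n+2}$ is the same, and the range is the intersection of the previous range with $\cX^{n+1}$. The element $\dot{\hat\cD}_0u_0$ belongs to $\cX^{n+1}$ and not to this range.

The last assertion follows from $y^\dagger\tau_3y=2\omega>0$ and $\Theta(\pi/2)\ne0$.
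\end{proof}

\section{The Einstein-Maxwell equations with sources.}\label{grav}

In this section $S\in\mathcal S$ is prescribed, and we solve \eqref{six}.

\subsection{The extreme Kerr-Newman solution as an instanton}

Put
\[
\sD(x)=\begin{pmatrix}x^{-1}&0&0\\0&1&0\\0&0&x\end{pmatrix},\qquad
\sN(\varsigma,Y)=\begin{pmatrix}1&\sqrt2\,\varsigma&|\varsigma|^2+2\ii Y\\0&1&\sqrt2\,\bar\varsigma\\0&0&1\end{pmatrix}.
\]
To four real functions $\Psi=(U,Y,\chi,\varpi)$ we associate the positive matrix $P=\sN^*\sD(\ee^{2U})\sN$, with $\varsigma=\chi-\ii\varpi$, and the forms
\[
\vartheta_\Psi=\big(dU,\ \ee^{-2U}(dY+\chi\,d\varpi-\varpi\,d\chi),\ \ee^{-U}d\chi,\ \ee^{-U}d\varpi\big).
\]
One computes $\frac18\operatorname{tr}(P^{-1}dP)^2=\sum_j(\vartheta_\Psi^j)^2$. These matrices fill a totally geodesic complex hyperbolic plane $\mathcal P$ in the space of positive matrices. The $\cT_j(\vartheta_\Psi)$ are the orthonormal components of the tension field $\dv_W(P^{-1}dP)$; cf.\ \cite{Mazur,Weinstein}.

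For the solution \eqref{KN} we have $p=d\varpi$ and $q=dY+\chi\,d\varpi-\varpi\,d\chi$ for suitable $\varpi,Y$. The corresponding matrix $P_0$ satisfies $\dv_\rho(P_0^{-1}dP_0)=0$.

By \eqref{KN}, the functions $\chi/\sin^2\theta$, $p(\de_\theta)/\sin\theta$ and $q(\de_\theta)/\sin^3\theta$ are smooth in $(r,\cos\theta)$ for $r\ge0$, and are symbols of order zero as $r\to\infty$. The radial components of $p$ and $q$ vanish on the axis. Hence $\sN$ has constant values $\sN_\pm$ on the two half-axes. Write $\sN(\varsigma,Y)=\sN(\varsigma_\pm,Y_\pm)\sN_\pm$, which leaves the form of $\vartheta_\Psi$ unchanged. Integration in $\theta$ shows that $\varsigma_\pm/\sin^2\theta$ and $Y_\pm/\sin^4\theta$ have the same smoothness and symbol properties on the sectors $\mathcal U_+=\{\theta<2\pi/3\}$ and $\mathcal U_-=\{\theta>\pi/3\}$, respectively.

We now lift to $\CC^2$ by \eqref{lift}, with $x_j=|w_j|$. On $\mathcal U_\pm$ we use the frames $\sF=\sD(f)\sN_\pm$. For the \emph{inner} frames $f=(w_2/w_1)^{\pm1}$, and for the \emph{outer} frames $f=2w_1w_2$. For any $P\in\mathcal P$,
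\begin{equation}\label{gauss}
H_\sF:=(\sF^*)^{-1}P\sF^{-1}=\tilde\sN^*\,\sD(\ee^{2U}/|f|^2)\,\tilde\sN ,
\end{equation}
where $\tilde\sN$ is unipotent upper triangular with entries
\[
\tilde\sN_{12}=\sqrt2\,\varsigma_\pm/f,\qquad\tilde\sN_{23}=\sqrt2\,\bar\varsigma_\pm/f,\qquad\tilde\sN_{13}=(|\varsigma_\pm|^2+2\ii Y_\pm)/f^2 .
\]
Take $P=P_0$. In an inner frame $H_\sF$ is a smooth positive function of $r\ge0$ and $f$, also at $f=0$. In an outer frame $H_\sF-1$ is $O(1/r)$ at infinity, with symbol estimates on $\RR^4$.

\begin{lemma}\label{inst}
There is a constant matrix $\mathsf g$ such that, with $\sG=\sD(w_2/w_1)\mathsf g$, the matrix $H_0=(\sG^*)^{-1}P_0\sG^{-1}$ extends to a smooth positive matrix on all of $\CC^2$. It solves
\begin{equation}\label{HE}
\textstyle\sum_{j=1}^2\de_{\bar w_j}\big(H_0^{-1}\de_{w_j}H_0\big)=0 .
\end{equation}
The transition matrices $\sF\sG^{-1}$ are holomorphic and invertible on $\mathcal U_\pm\setminus\{0\}$.
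\end{lemma}
\begin{proof}
The limit of $P_0$ as $r\to0$ is a harmonic map depending only on $\theta$. It is therefore a geodesic of $\mathcal P$ with affine parameter $\log\tan\frac\theta2$, and its behaviour as $\theta\to0$ shows that it has unit speed. The isometries of $\mathcal P$ act transitively on unit tangent vectors. So the limit equals $\mathsf g^*\sD(\tan^2\frac\theta2)\mathsf g=\sG^*\sG$ for some $\mathsf g$.

For an inner frame, $\sF\sG^{-1}$ is a Laurent polynomial in $f$, and $(\sF\sG^{-1})^*H_\sF|_{r=0}(\sF\sG^{-1})=1$. Thus it and its inverse are bounded near $f=0$, hence holomorphic there. An outer frame differs from the inner one by a diagonal factor that is holomorphic and invertible on the sector.

Consequently $H_0$ is a smooth function of $r\ge0$ and $[w_1:w_2]$, equal to $1$ at $r=0$. As $r=|w|^2$, it is $C^{1,1}$ on $\CC^2$.

For a function $P$ of $(x_1,x_2)$ one has
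\[
4r\dv_\rho(P^{-1}dP)=4\textstyle\sum_j\de_{\bar w_j}(P^{-1}\de_{w_j}P),
\]
and the right-hand side is covariant under holomorphic changes of frame. So \eqref{HE} holds off the axes, that is, almost everywhere. It is a semilinear elliptic system, and $H_0$ is smooth.
\end{proof}

Let $\nabla$ be the Chern connection of $H_0$ on endomorphisms, and $\Delta_0$ its rough Laplacian. By \eqref{HE}, $\Delta_0=4\sum_j\de_{\bar w_j}\nabla_{w_j}$. We define the spaces $C^j_\nu$ of endomorphisms using the frame $\sG$ for $r\le2$ and the outer frames for $r\ge1$. Let $\cY^j_\nu$ be the closed subspace of those $X$ for which, off the axes, $\sG^{-1}X\sG$ depends only on $(x_1,x_2)$ and $P_0\sG^{-1}X\sG$ is tangent to $\mathcal P$ at $P_0$.

\begin{lemma}\label{iso}
$\Delta_0:\cY^{n+2}_\delta\to\cY^n_{\delta+1}$ is an isomorphism.
\end{lemma}
\begin{proof}
Kato's inequality gives $\Delta_{\RR^4}|X|\ge-|\Delta_0X|$. Moreover $-\Delta_{\RR^4}(1+r)^{-\delta}\ge4\delta(1-\delta)(1+r)^{-\delta-1}$. Solving Dirichlet problems on large balls, and using the maximum principle and Schauder estimates, we find that $\Delta_0:C^{n+2}_\delta\to C^n_{\delta+1}$ is an isomorphism.

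Let $\Delta_0X\in\cY^n_{\delta+1}$. By uniqueness, $X$ has the required torus invariance. Off the axes, $\Delta_0$ is a multiple of the complexified Jacobi operator of $P_0$. Since $\mathcal P$ is totally geodesic, this operator preserves the tangent part of $X$ and its orthogonal complement $X^\perp$. Thus $|X^\perp|$ is bounded, is subharmonic off a set of codimension two, and tends to zero at infinity. Hence $X^\perp=0$.
\end{proof}

For small $X\in\cY^{n+2}_\delta$ put
\[
P=P_0\exp(\sG^{-1}X\sG)\in\mathcal P,\qquad\text{that is,}\quad H=H_0\ee^X .
\]
This defines $\Psi$. By \eqref{gauss}, the quantities $\ee^{2U}/|f|^2$, $\varsigma_\pm/f$ and $Y_\pm/f^2$ are real-analytic functions of $H_\sF$. So they are $C^{n+2,1/2}$ across the axis, and in the outer frames they equal $(1,0,0)+O(r^{-\delta})$. The last two carry the phases of $f^{-1}$ and $f^{-2}$, so they vanish on the axis.

Restrict to real $w_1,w_2$ of either sign. Then $f$ and $\varsigma_\pm/f$ are odd under reflection across the axis, while $\ee^U/f$ and $Y_\pm/f^2$ are even, where $\ee^U$ is continued as an odd function. Write
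\[
\frac{d\varsigma_\pm}f=d\Big(\frac{\varsigma_\pm}f\Big)+\frac{\varsigma_\pm}{f}\,\frac{df}f,\qquad
\frac{dY_\pm}{f^2}=d\Big(\frac{Y_\pm}{f^2}\Big)+2\,\frac{Y_\pm}{f^2}\,\frac{df}f .
\]
Dividing by $f$ a function that vanishes on the axis costs one derivative. We obtain
\begin{equation}\label{est1}
\begin{gathered}
\sigma-\log(1+1/r),\ \ \ee^{-U}\chi=\bar O_{n+2}\big((1+r)^{-\delta}\big),\\
\vartheta^1_\Psi,\ \vartheta^2_\Psi,\ \vartheta^3_\Psi=\bar O_{n+1}\big(r^{-1}(1+r)^{-\delta}\big).
\end{gathered}
\end{equation}
Moreover $\vartheta_\Psi^1$ is even and vanishes on the axis, and $\vartheta_\Psi^2,\vartheta_\Psi^3$ are odd.

\subsection{Solution of the reduced equations}

\begin{theorem}\label{sources}
For $S$ near $0$ in $\mathcal S$ there is a solution of \eqref{six} which equals \eqref{KN} at $S=0$. It satisfies \eqref{est1} with $\vartheta$ in place of $\vartheta_\Psi$, and
\begin{equation}\label{est2}
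\ell,\ \zeta=\bar O_{n+2}\big((1+r)^{-\delta}\big),\qquad \Omega,\ \Phi=O_{n+2}\big(r/(1+r)\big),\qquad \zeta|_{\rho=0}=0 .
\end{equation}
It depends smoothly on $S$ in the norms of \eqref{est1} and \eqref{est2}.
\end{theorem}
\begin{proof}
\emph{The function $W$.} Put $W=\rho\ee^\ell$. The equation $\Delta W=S_1$ becomes $\Delta_{\RR^6}\ee^\ell=4rS_1/\rho$ on $\RR^3\times\RR^3$. By \eqref{flat} the right-hand side is in $C^n_{\delta+1}$. There is a unique solution with $\ee^\ell-1\in C^{n+2}_\delta$. By Appendix \ref{even}, on $\CC^2$ we have $\ell\in C^{n+2}_\delta$ and $x_j^{-1}\de_{x_j}\ell\in C^n_{\delta+1}$.

\emph{The potentials.} Put
\[
\eta_j=\Big(\int_0^rS_{j+1}(r',\theta)\,r'dr'\Big)d\theta,\qquad j=1,2 .
\]
The norms $O_j$ are compatible with dilations, so $\eta_j=O_{n+1}(\varrho^K/r)$. For any $\Psi$, the forms
\[
p=d\varpi+\eta_1,\qquad q=dY+\chi\,d\varpi-\varpi\,d\chi+2\chi\eta_1+\eta_2
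\]
solve the second and third equations of \eqref{six}. They give $\vartheta=\vartheta_\Psi+\vartheta_\eta$, where by \eqref{est1}
\[
\vartheta_\eta=\big(0,\ \ee^{-2U}(2\chi\eta_1+\eta_2),\ 0,\ \ee^{-U}\eta_1\big)=O_{n+1}\big(\varrho^{K-3}(1+r)^{-2}\big).
\]
Since $\vartheta_\Psi$ and $d\log W$ are $O_{n+1}(1/\rho)$, the fourth equation of \eqref{six} takes the form
\begin{equation}\label{tension}
\cT(\vartheta_\Psi)=\mathcal R,\qquad
\mathcal R:=(S_4,0,S_5,0)+\cT(\vartheta_\Psi)-\cT(\vartheta_\Psi+\vartheta_\eta),
\end{equation}
with $\mathcal R=O_n\big(\varrho^{K-6}(1+r)^{-3}\big)$. Note that $\mathcal R=0$ when $S=0$.

\emph{The map $\Psi$.} Multiply \eqref{tension} by $4r$ and write it as a matrix equation in the frame $\sG$. Its left-hand side is
\[
\mathcal E=4\sum_j\de_{\bar w_j}\big(\ee^{-X}\nabla_{w_j}\ee^X\big)
+2\sum_j\frac{\de_{x_j}\ell}{x_j}\big(\mathsf m_j+w_j\ee^{-X}\nabla_{w_j}\ee^X\big),
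\]
where $\mathsf m_j=w_j\sG P_0^{-1}(\de_{w_j}P_0)\sG^{-1}$. In each of our frames, $\mathsf m_j$ is $w_jH_0^{-1}\de_{w_j}H_0$ plus a constant diagonal matrix. So it is smooth, and is a symbol of order zero. Hence $\mathcal E\in C^n_{\delta+1}$.

In a frame $\sF$, the orthonormal basis in which $\mathcal R$ is expressed consists of constant matrices conjugated by $\sD(\ee^U/f)\tilde\sN$. The only non-smooth factor here is the phase of $f$, whose derivatives cost powers of $\varrho^{-1}$. By \eqref{flat}, the right-hand side is therefore an element $\mathcal R'$ of $C^n_{\delta+1}$ if $K\ge n+7$.

Conjugation by $\ee^{X/2}$ is parallel transport from $P$ to $P_0$. Thus
\[
(S,X)\longmapsto\ee^{X/2}(\mathcal E-\mathcal R')\ee^{-X/2}
\]
maps a neighbourhood of $0$ in $\mathcal S\times\cY^{n+2}_\delta$ to $\cY^n_{\delta+1}$. It is built from bounded linear maps, products and analytic functions, so it is smooth. It vanishes at $0$, and its derivative in $X$ there is $\Delta_0$. Lemma \ref{iso} and the implicit function theorem give $X=X(S)$.

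\emph{The functions $\Omega$ and $\Phi$.} Now $\cT_1=\cT_3=0$, so \eqref{inv} can be integrated. Since $\vartheta^1$ vanishes on the axis,
\begin{equation}\label{dOm}
d\Omega=O_{n+1}\big((1+r)^{-2-\delta}\big),\qquad d\Phi=O_{n+1}\big((1+r)^{-1-\delta}\big).
\end{equation}
The same bounds hold with $\bar O_n$. Hence $\Omega$ and $\Phi$ have limits at $r=0$, which we set to zero. They also have limits $\Omega_\infty,\Phi_\infty$ at infinity.

\emph{The function $\gamma$.} The last equation of \eqref{six} reads
\[
\Delta\zeta=S_6-2\Delta\sigma-2\sigma_\rho/\rho-|\nabla\sigma|^2-\textstyle\sum_{j=1}^3|\vartheta^j|^2 .
\]
The right-hand side is $\bar O_n(r^{-2}(1+r)^{-\delta})$. We solve with $\zeta=0$ on both half-axes. The function $\min(1,r^{-\delta})\sin(\frac78\theta+\frac\pi{16})$ is a barrier, so Schauder estimates give a solution obeying \eqref{est2}. It is the only bounded solution, and in particular it agrees with \eqref{KN} when $S=0$.
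\end{proof}

\section{The coupled system.}\label{coupled}

Let $\hat\cD[S,c]$ be the Dirac operator with parameters $(c\mu,ce)$ on the fields of Theorem \ref{sources}. The scalar coefficients of its zeroth order terms are multiples of
\[
\frac{\rho\,\ee^{\zeta+2\sigma-\ell}}{1+\rho}(m\Omega-ce\Phi),\qquad
\frac{\ee^\zeta(m-ce\chi)}{1+\rho},\qquad
\frac{c\rho\,\ee^{\zeta+\sigma}}{1+\rho},\qquad
\frac{\rho\,\vartheta^1}{1+\rho}.
\]
By \eqref{est1} and \eqref{est2} all of them are $O_{n+1}(1)$, and they depend smoothly on $(S,c)$. So $(S,c,u)\mapsto\hat\cD[S,c]u$ is a smooth map from a neighbourhood of $(0,1,u_0)$ in $\mathcal S\times\RR\times\cX^{n+2}$ to $\cX^{n+1}$.

Let $\mathbf S(S,c,u)$ be the sources in \eqref{six} produced by the spinor \eqref{spinor} on these fields. They are quadratic forms in $(u,\nabla u)$. Their coefficients are polynomials in $c$, $W^{\pm1}$, $\ee^{\pm U}$, $\ee^{\pm\gamma}$, $\Omega,\chi,\Phi$ and first derivatives of these functions. The coefficients are therefore $O_{n+1}(\varrho^{-C}(1+r)^C)$, with an absolute exponent $C$. On the other hand, $u\in\cX^{n+2}$ implies
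\begin{equation}\label{udecay}
u=O_{n+2}\big(\varrho^{K-1}\ee^{-\kappa r/8}\big).
\end{equation}
For large $K$ it follows that $\mathbf S$ is a smooth map into $\mathcal S$.

Choose a bounded linear functional $L$ on $\cX^{n+2}$ with $Lu_0=1$, and consider
\begin{equation}\label{system}
S=\varepsilon^2\,\mathbf S(S,c,u),\qquad\hat\cD[S,c]u=0,\qquad Lu=1 .
\end{equation}
At $\varepsilon=0$ this system has the solution $(0,1,u_0)$. The derivative in $(S,c,u)$ at that point is block triangular. One diagonal block is the identity of $\mathcal S$. The other is
\[
(c',u')\mapsto\big(\hat\cD_0u'+c'\dot{\hat\cD}_0u_0,\ Lu'\big),
\]
which is invertible by Lemma \ref{fred}. The implicit function theorem gives a smooth curve $(S_\varepsilon,c_\varepsilon,u_\varepsilon)$ of solutions.

Let $\psi$ be the spinor \eqref{spinor} with $u=\varepsilon u_\varepsilon$. By Lemma \ref{real}, the fields $(g,A,\psi)$ satisfy, for $\rho>0$, all the equations \eqref{EDM} with parameters $(c_\varepsilon\mu,c_\varepsilon e)$, except possibly $\mathcal Q=0$. We obtain this last equation from the Cauchy-Riemann form of the Bianchi identity, a device also used in \cite{Wiseman}.

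\begin{lemma}\label{bianchi}
$\mathcal Q=0$.
\end{lemma}
\begin{proof}
Let $E$ be the difference between the two sides of the Einstein equations. It is divergence free, because the Dirac and Maxwell equations hold. Its only non-zero components form a trace-free tensor in the $(\rho,z)$ plane. For such a tensor, vanishing divergence means
\[
\de_\rho(WE_{\rho\rho})+\de_z(WE_{\rho z})=0,\qquad \de_\rho(WE_{\rho z})+\de_z(WE_{zz})=0 .
\]
Hence $\mathcal Q=WE_{\xi\xi}$ is holomorphic on $\HH$.

When \eqref{constraint} is written in terms of $\ell,\sigma,\zeta$, the singular terms cancel:
\begin{equation}\label{Q2}
\begin{gathered}
\mathcal Q=\ee^\ell\big[(2\rho\ell_\xi-\ii)\zeta_\xi+\rho\,\mathcal N\big],\\
\mathcal N=4\sigma_\xi\ell_\xi-\ell_{\xi\xi}-\ell_\xi^2-2\sigma_\xi^2-2\textstyle\sum_{j=1}^3(\vartheta^j_\xi)^2-8\pi T_{\xi\xi}.
\end{gathered}
\end{equation}
So $\mathcal Q$ is continuous up to the half-axes, and $|\mathcal Q|\le Cr^{-1}(1+r)^{-\delta}$. On the half-axes $\zeta=0$, so there $\mathcal Q=-\frac12\ee^\ell\zeta_\rho$ is real. By Schwarz reflection, $\xi\mathcal Q$ extends to a bounded holomorphic function on $\CC\setminus\{0\}$ which tends to zero at infinity. It therefore vanishes.
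\end{proof}

\section{Regularity on the axis and at the horizon.}\label{reg}

We call a function of $(r,\theta)$ \emph{regular} if it is of class $C^j$ up to $r=0$ and across $\theta=0,\pi$, where $j\to\infty$ as $n\to\infty$. The argument below has a fixed number of steps, and each loses either a bounded number or half of the derivatives. So $j$ can be made as large as we need.

By Appendix \ref{even}, a regular function that is even about $\theta=0,\pi$ is a regular function of $(r,\cos\theta)$, hence a function on $[0,\infty)\times S^2$. If it also vanishes on the axis, it is $\sin^2\theta$ times such a function.

The matrix $H$ and the function $\ell$ are $C^{n+2}$ on $\CC^2$ and invariant under $w\mapsto-w$. At $w=\sqrt r\,(\cos\frac\theta2,\sin\frac\theta2)$ they are thus even in $\sqrt r$, and hence regular. By \eqref{gauss} and the discussion leading to \eqref{est1}, we obtain the following.
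\begin{itemize}
\item The functions $\ell$, $\sigma+\log r$ and $\chi$ are regular and even, and $\chi$ vanishes on the axis.
\item The functions $\vartheta^j(\de_r)$, $0\le j\le3$, and $\vartheta^j(\de_\theta)$, $1\le j\le3$, are regular. The form $\vartheta^1$ vanishes on the axis.
\end{itemize}
The terms $\vartheta_\eta$ and $T$ vanish to high order in $\varrho$ and do not affect these statements.

Lemma \ref{bianchi} and \eqref{Q2} give
\[
\zeta_\xi=\frac{\rho\,\mathcal N}{\ii-2\rho\ell_\xi}.
\]
By the parities found after \eqref{est1}, the even extension of $\zeta$ satisfies this identity for $\rho<0$ too. Multiplied by $\xi$, the right-hand side is regular. So $\zeta_\theta$ is regular, and $\zeta=\int_0^\theta\zeta_\theta\,d\theta$ is regular, even, and zero on the axis.

The functions $r^{-1}W\ee^{-U}$ and $r^{-1}\sin\theta\,W\ee^{-2U}$ are regular. Hence \eqref{inv} shows that $\Omega$ and $\Phi$ are regular and even, with $\Omega_\theta,\Phi_\theta=O(r^2)$. Therefore
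\begin{equation}\label{rigid1}
\Omega=\Omega_1r+O(r^2),\qquad\Phi=\Phi_1r+O(r^2),
\end{equation}
with constants $\Omega_1,\Phi_1$. To extend the metric we need one more property of this kind. It concerns the regular even function
\[
Z=\log(r^2\ee^\gamma/W)=\zeta+2(\sigma+\log r)-\ell .
\]

\begin{lemma}\label{rigid2}
$Z=Z_0+Z_1r+O(r^2)$, with constants $Z_0,Z_1$.
\end{lemma}
\begin{proof}
In the conformal coordinates $(s,\theta)$, the function $\gamma$ is replaced by $\tilde\gamma=\gamma+s$. Up to source terms that are $O(r^2)$, the first and last equations of \eqref{six} and the real part of $\xi^2\mathcal Q=0$ read
\begin{gather*}
(W_{ss}+W_{\theta\theta})/W=0,\qquad \tilde\gamma_{ss}+\tilde\gamma_{\theta\theta}=-|\vartheta_s|^2-|\vartheta_\theta|^2,\\
\frac{\tilde\gamma_sW_s-\tilde\gamma_\theta W_\theta}W-\frac{W_{ss}-W_{\theta\theta}}{2W}=|\vartheta_s|^2-|\vartheta_\theta|^2 ,
\end{gather*}
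where $|\vartheta_s|^2=\sum_j\vartheta^j(\de_s)^2$ and similarly for $\theta$. Subtract the third equation from the second, and insert $\tilde\gamma=\log W-s+Z$. This gives
\[
W^{-1}(WZ_\theta)_\theta=-2|\vartheta_s|^2-r^2(Z+\ell)_{rr}+r^2\ell_r(Z+\ell)_r+O(r^2).
\]
The right-hand side is $O(r^2)$. Since $W=r\ee^\ell\sin\theta$, integration from $\theta=0$ gives $Z_\theta=O(r^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $v=t+t_*(r)$ and $\phi'=\phi+\phi_*(r)$, where
\[
t_*'=\ee^{Z_0}(r^{-2}+Z_1r^{-1}),\qquad\phi_*'=\Omega_1\ee^{Z_0}r^{-1}.
\]
The lapse $N=W\ee^{-U}$ is $r$ times a positive regular function. The metric becomes
\begin{multline*}
g=N^2\big[-dv^2+2t_*'\,dv\,dr+(\ee^{2Z}r^{-4}-t_*'^2)\,dr^2\big]\\
+r^2\ee^{2\sigma}\Big[\ee^{2\zeta}d\theta^2+\sin^2\theta\,\big(d\phi'-\Omega\,dv+(\Omega t_*'-\phi_*')\,dr\big)^2\Big].
\end{multline*}
By \eqref{rigid1} and Lemma \ref{rigid2}, the functions $N^2t_*'$, $N^2(\ee^{2Z}r^{-4}-t_*'^2)$ and $\Omega t_*'-\phi_*'$ are regular. The first is positive at $r=0$. Also $\zeta/\sin^2\theta$ is regular. So for large $n$, $g$ is a $C^{k+1}$ Lorentzian metric on $\RR\times[0,\infty)\times S^2$.

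In the same way, $A+\Phi_1\ee^{Z_0}dr/r$ is $C^{k+1}$, and it is gauge equivalent to $A$ in the exterior.

The passage to this gauge and to a regular spin frame multiplies $\psi$ by a matrix whose first $k$ derivatives grow at most like a power of $\varrho^{-1}$ near the axis and the horizon. This power depends only on $k$. By \eqref{udecay}, for large $K$ the spinor is $C^k$ when extended by zero to the axis and the horizon. The equations \eqref{EDM} then hold everywhere by continuity.

The hypersurface $\{r=0\}$ is null and is generated by the Killing field $\de_v$, whose squared norm is $O(r^2)$. So it is a degenerate Killing horizon. There $\nabla r$ is a positive multiple of $\de_v$, so no future-directed causal curve passes from it into $\{r>0\}$. From each point with $r>0$, the causal curve given by $d\theta=0$, $d\phi=\Omega\,dt$, $dr=N\ee^{U-\gamma}dt$ escapes to infinity. This proves (i).

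For (ii), put $\hat\phi=\phi-\Omega_\infty t$ and subtract $\Phi_\infty dt$ from $A$. Then
\[
g=-\ee^{2\ell-2\sigma}dt^2+\ee^{2\sigma}\Big[\ee^{2\zeta}(d\rho^2+dz^2)+\rho^2\big(d\hat\phi-(\Omega-\Omega_\infty)dt\big)^2\Big].
\]
By \eqref{est1}, \eqref{est2} and \eqref{dOm}, the even functions
\[
\ell,\quad\sigma,\quad\frac{\zeta}{\sin^2\theta},\quad r(\Omega-\Omega_\infty),\quad\Phi-\Phi_\infty,\quad\frac{\chi}{r\sin^2\theta}
\]
are $O(r^{-\delta})$ at infinity, with the corresponding bounds on their derivatives. This is (ii).

In these coordinates and this gauge, the frequency of $\psi$ is $-m\Omega_\infty+c_\varepsilon e\Phi_\infty$. It tends to \eqref{omega} as $\varepsilon\to0$. Exponential decay and finiteness of the norm follow from \eqref{udecay}. By Lemma \ref{fred}, for small $\varepsilon>0$ we have $\psi^\dagger\beta\psi>0$ at some point of the equator, and the scalar curvature is non-zero there. This gives (iii).

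All the constructions are continuous in $\varepsilon$, which gives (iv). Finally, the rescaling \eqref{scale} with $c=c_\varepsilon\to1$ restores the parameters $(\mu,e)$ and preserves (i)--(iv).
\end{proof}

\section{Conclusions}

We have shown that the Einstein-Dirac-Maxwell equations have asymptotically flat black hole solutions with a time-periodic, normalizable Dirac field outside the horizon. No self-interaction or non-minimal coupling is needed, and the mass and charge of the field are arbitrary. The absence of superradiance therefore does not prevent Dirac hair. The hair is synchronized with the horizon: $\omega_\varepsilon=m\Omega_H+e\Phi_H$, where $\Omega_H$ and $\Phi_H$ are the angular velocity and the electric potential of the horizon relative to infinity. Our solutions rotate and are extreme, so they are consistent with the non-existence results recalled in the introduction.

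The spinor is treated as a classical field, as in \cite{FSY2}. Under \eqref{scale} the integral $\int\psi^\dagger\psi$ is multiplied by $c^2$. Each solution can thus be normalized to describe one particle, at the price of rescaling $\mu$ and $e$.

The result has limits. The azimuthal number grows with the required regularity $k$, and we do not claim that the horizon is $C^\infty$. The proof uses a strongly charged black hole, so it does not cover Schmid's bound states on extreme Kerr. It also uses the harmonic map structure, which is lost in the presence of a cosmological constant, as in \cite{BC}. These cases, and the stability of the solutions, remain open.

\appendix

\section{Even functions}\label{even}

Let $f(x,y)$ be even in the real variable $x$, and let $y$ be a vector of further variables.

First, $x^{-1}\de_xf=\int_0^1f_{xx}(tx,y)\,dt$ is again even, and it has two derivatives fewer than $f$. Iterating, if $f\in C^{2j}$ then $f$ is a $C^j$ function of $(x^2,y)$.

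Second, $f$ is locally $C^{j,1/2}$ if and only if $f(|X|,y)$, $X\in\RR^d$, is, and the norms are equivalent. One implication is restriction to a line. For the other, fix $(X_0,y_0)$ with $|X_0|=R>0$, and let $f_0$ be the Taylor polynomial of degree $j$ of $f$ at $(0,y_0)$. It is even in $x$, so $f_0(|X|,y)$ is a polynomial with bounded coefficients.

On the ball of radius $R/2$ about $(R,y_0)$, the derivatives of $f-f_0$ of order $i\le j$ are $O(R^{j+1/2-i})$, and those of order $j$ have bounded H\"older seminorm. By scaling, composition with $|X|$ preserves these bounds. So $f(|X|,y)$ is uniformly $C^{j,1/2}$ on such balls. Its derivatives of order $i$ differ by $O(R^{j+1/2-i})$ from those of $f_0(|X|,y)$, whose coefficients are H\"older continuous in $y_0$. The assertion follows.

Applying this to $x_1$ and $x_2$ in turn, on the unit ball and on rescaled dyadic annuli, shows that the spaces $C^j_\nu$ of functions of $(x_1,x_2)$ do not depend on $d$.

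\end{document}
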